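\documentclass[10pt,oneside,a4paper]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{known}{Theorem}
\newtheorem{itheo}{Theorem}
\renewcommand{\theitheo}{\Alph{itheo}}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{cyr}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{cyr}{"58}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathrm{H}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
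\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Fr}{\mathrm{Fr}}
\renewcommand{\epsilon}{\varepsilon}

\title{Counting elliptic curves with large Tate--Shafarevich groups over $\F_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract --}
Let $K=\F_q(t)$, with $q$ prime to $6$. Goldfeld and Szpiro showed that the Tate--Shafarevich group of an elliptic curve over $K$ with separable $j$-invariant and conductor $N$, if finite, has order at most $N^{1/2+o(1)}$. We count the curves which reach a given smaller exponent. Let $1/12\le\sigma<1/2$, and fix $q$ large enough in terms of $\sigma$. Then at least $X^{1-2\sigma-o(1)}$ of these curves have conductor at most $X$ and a finite Tate--Shafarevich group of order at least $X^\sigma$. For every $q$, their number is at most $X^{1-2\sigma+O(1/\log q)}$.

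The lower bound rests on an asymptotic formula for the mean central $L$-value in families whose size is an arbitrarily small power of the conductor. We derive it from a cohomological stability theorem, proved directly in characteristic $p$.

\smallskip
\noindent{\it 2020 Math.\ Subj.\ Classification:} 11G05, 11G40, 14G10, 14F20.

\section*{Introduction}

\subsection{How often is the Tate--Shafarevich group large?}
Let $\F_q$ be a finite field of characteristic $p\ge5$, and let $K=\F_q(t)$. We measure an elliptic curve $E/K$ by its height $H(E)=q^{\frac1{12}\deg\Delta_{\min}(E)}$ and its numerical conductor $N(E)=q^{\deg\cN(E)}$. We call $E$ \emph{separable} if $j(E)\notin K^p$. Both invariants bound the order of the Tate--Shafarevich group.

\begin{known}[Goldfeld--Szpiro \cite{GS}]\label{GS}
If $E/K$ is separable and $\sha(E)$ is finite, then
$|\sha(E)|\ll_{q,\epsilon}H(E)^{1+\epsilon}\le N(E)^{1/2+\epsilon}$ for every $\epsilon>0$.
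\end{known}

Over $\Q$, de Weger \cite{dW} conjectured that the exponents $1$ and $1/2$ are attained. Mai and Murty \cite{MM} obtained the exponent $1/4$ in the conductor from quadratic twists, assuming the Birch and Swinnerton-Dyer (BSD) conjecture. Over $K$, Griffon and de Wit \cite{GdW} constructed pairwise non-isogenous curves with $|\sha(E)|=H(E)^{1+o(1)}=N(E)^{1/4+o(1)}$. Griffon \cite{Gr} had proved that the Legendre curves $y^2=x(x+1)(x+t^d)$ satisfy $|\sha|\cdot\mathrm{Reg}=N^{1/2+o(1)}$, so that those of rank $0$ attain the exponent $1/2$.

These last two results depend on closed formulae for the $L$-function, and each concerns only $O_q(\log X)$ curves of conductor at most $X$. They leave the following question open: \emph{how many elliptic curves have a Tate--Shafarevich group of a given size? In particular, do curves close to the Goldfeld--Szpiro bound occur only in such sparse sequences?}

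Let $\cS_q(X,\sigma)$ be the number of $K$-isomorphism classes of separable elliptic curves $E/K$ such that
\[ N(E)\le X \qquad\text{and}\qquad X^\sigma\le|\sha(E)|<\infty. \]
Separability cannot be dropped, because Frobenius isogenies would make the count infinite \cite[\S1.5]{GdW}. We obtain the following answer.

\begin{itheo}\label{A}
For every $\sigma\in[1/12,1/2)$, as $q$ runs through the prime powers prime to $6$,
\[ \lim_{q\to\infty}\ \liminf_{X\to\infty}\frac{\log\cS_q(X,\sigma)}{\log X}
=\lim_{q\to\infty}\ \limsup_{X\to\infty}\frac{\log\cS_q(X,\sigma)}{\log X}=1-2\sigma. \]
\end{itheo}

At $\sigma=1/12$ the exponent is $5/6$, the one in Watkins's heuristic \cite{Wa} for the number of all elliptic curves of bounded conductor. It decreases linearly to $0$ at the Goldfeld--Szpiro bound. Related counts over $\Q$, of $abc$ triples and of curves with large Szpiro ratio, are studied in \cite{Ma,FNT}.

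\subsection{Thin families with large Tate--Shafarevich groups}
Theorem \ref{A} is an immediate consequence of our main result, in which $q$ is fixed.

\begin{itheo}\label{B}
There is an absolute constant $C>0$ such that, for all $q$ prime to $6$ and all $\sigma\in[1/12,1/2]$:
\begin{enumerate}[(1)]
\item If $\sigma<1/2-C/\log q$, then $\cS_q(X,\sigma)\ge X^{1-2\sigma-o(1)}$ as $X\to\infty$. This remains true if one counts only curves of analytic rank $0$.
\item One has $\cS_q(X,\sigma)\ll_q X^{1-2\sigma+C/\log q}$.
\end{enumerate}
\end{itheo}

In particular, for small $\epsilon>0$ and $q>\exp(C/\epsilon)$, de Weger's inequality $|\sha(E)|\ge N(E)^{1/2-\epsilon}$ holds for at least $X^{2\epsilon-o(1)}$ separable curves of conductor at most $X$.

The results are unconditional, but they are not complete. Item {\it(1)} says nothing for small $q$, and for fixed $q$ the two exponents differ by $C/\log q$. We prove nothing about de Weger's conjecture over $\Q$.

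The difficulty in {\it(1)} is that the candidate curves, those with $H(E)\ge N(E)^{1/2-\epsilon}$, form very thin families. We have to show that $L(E,q^{-1})$ is not small for many members of a family of size about $X^{2\epsilon}$. This is far too short an average for the usual method of the approximate functional equation. We evaluate it nonetheless.

\begin{itheo}\label{C}
There is an absolute constant $C_0>0$ with the following property. Let $m\ge1$ and $e\ge0$, put $h=m+e$, and assume that $m\ge C_0h/\log q$. Fix $D\in\F_q[t]$ of degree $2e$, and consider one of the two families
\begin{align*}
\mathrm{(L)}&\quad y^2=x(x-DA)(x-B), && \deg A\le2m,\ \deg B\le 2m,\\
\mathrm{(W)}&\quad y^2=x^3+D^2Ax+D^3B, && \deg A\le4m,\ \deg B\le6m.
\end{align*}
If $A,B\in\F_q[t]$ define a separable elliptic curve, let $\cL(A,B)$ be its central $L$-value, without the Euler factors at $\infty$ and at the places where the model is not minimal. Otherwise let $\cL(A,B)=0$. Then the mean value of $\cL(A,B)$ is
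\[ \mathfrak S_D+O(q\,2^{-h}), \]
where $\mathfrak S_D=1+O(1/q)$ is the product of the local mean values. The implied constants are absolute.
\end{itheo}

For fixed large $q$, moments of quadratic Dirichlet $L$-functions were computed by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW}, together with Miller, Patzt, Petersen and Randal-Williams \cite{MPPR}. Their work follows the strategy of Ellenberg, Venkatesh and Westerland \cite{EVW}. We take from \cite{BDPW,MPPR} the idea of seeking a stable range which does not depend on the coefficient system. They prove stability with braid groups, in characteristic $0$. Our proof uses vanishing cycles and perverse sheaves, whose value for such sums was shown by Sawin (see \cite{Saw}).

\subsection{Organisation of the paper}
Section \ref{s1} recalls the link between $\sha(E)$ and $L(E,q^{-1})$. In section \ref{s2} we introduce the affine space $V_m$ of pairs $(A,B)$, and a sheaf $\cV$ on it whose exterior powers give the coefficients of the $L$-functions.

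The central step is Theorem \ref{stab}. It says that the cohomology groups of $\wedge^n\cV$ on $V_m$ and on $V_{m-1}$ agree in a range of weights which is linear in $m$ and \emph{independent of $n$ and $D$}. The idea is as follows. The cohomology in question is the stalk at the origin of a complex on $V_m$. By Artin vanishing, this stalk can be studied, in degrees below $c$, along any cone of dimension $c+1$. We choose a cone of surfaces having at least $c$ prescribed singular points, which deform independently. Each of these points raises the degree of vanishing by one, because of its local monodromy. The local analysis is in section \ref{s3}, and the global argument in section \ref{s4}.

In section \ref{s5} we bound the number of Frobenius eigenvalues involved and deduce Theorem \ref{C}. Section \ref{s6} bounds the number of curves of given height and conductor. Theorem \ref{B} is proved in section \ref{s7}.

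\numberwithin{equation}{section}

\section{Invariants of elliptic curves over function fields}\label{s1}

\subsection{Models and conductor}
We view polynomials of degree at most $i$ as sections of $\O(i)$ on $\P^1$. An elliptic curve $E/K$ with $H(E)=q^h$ has a model $y^2=x^3+Ax+B$, with $A,B$ sections of $\O(4h),\O(6h)$, which is minimal at all places including $\infty$. Since $p\ge5$, its Tate module is tamely ramified. The conductor exponent is $0$, $1$ or $2$ according as the reduced cubic is smooth, nodal or cuspidal.

\subsection{The BSD formula}
By theorems of Tate and Milne \cite{Ta,Mi} (see \cite[Thm.\ 1.1]{GdW}), if $E$ is non-isotrivial and $L(E,q^{-1})\ne0$, then $E(K)$ and $\sha(E)$ are finite, and
\begin{equation}\label{BSD}
|\sha(E)|=L(E,q^{-1})\cdot H(E)\cdot\frac{|E(K)|^2}{q\cdot\mathrm{Tam}(E)}.
\end{equation}
We will use the divisor bound: for fixed $q$, an effective divisor of degree $i$ on $\P^1_{/\F_q}$ has $q^{o(i)}$ effective subdivisors. The local Tamagawa number at a place $x$ is at most $1+\ord_x\Delta_{\min}(E)$, so $\mathrm{Tam}(E)=H(E)^{o(1)}$.

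\section{The elliptic curves $E_v$ and their sheaves}\label{s2}

Varieties are taken over $k=\overline{\F}_q$. Sheaves are constructible, with coefficients in $\Lambda=\overline{\Q}_\ell\simeq\mathbb C$ for some $\ell\neq p$. Weights, in the sense of \cite{De}, refer to any finite field of definition. For a locally closed subset $Z$, we write $\Lambda_Z$ for the constant sheaf on $Z$ extended by zero. The strict localisation of $P$ at $v$ is denoted by $P_{(v)}$.

\subsection{Definition}
We treat in parallel two families of cubics over the plane $\A^2$ with coordinates $(a,b)$:
\begin{align*}
\mathrm{(L)}&\quad y^2=x(x-a)(x-b), && (w_1,w_2)=(2,2), && \delta(a,b)=ab(a-b),\\
\mathrm{(W)}&\quad y^2=x^3+ax+b, && (w_1,w_2)=(4,6), && \delta(a,b)=4a^3+27b^2.
\end{align*}
Write $u\cdot(a,b)=(u^{w_1}a,u^{w_2}b)$. Away from the origin, the curve $\delta=0$ is smooth and the cubics over it are nodal.

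Fix $e\ge0$ and $D\in\F_q[t]$ of degree $2e$. Put $(\alpha,\beta)=(D,1)$ in case (L) and $(\alpha,\beta)=(D^2,D^3)$ in case (W). These are sections of $\O(w_1e)$ and $\O(w_2e)$. For $m\ge0$, let $V_m$ be the affine space of pairs $v=(A,B)$ of sections of $\O(w_1m)$ and $\O(w_2m)$, and put $h=m+e$. We let $E_v$ be the cubic with $(a,b)=(\alpha A,\beta B)$, and we set
\[ \omega_v=\frac{w_1ab'-w_2a'b}{\alpha\beta}=w_1AB'-w_2A'B+\Big(w_1\frac{\beta'}\beta-w_2\frac{\alpha'}\alpha\Big)AB. \]
This is a rational section of $\O((w_1+w_2)m-2)$ with at most simple poles. Up to sign, the same formula computes it in the coordinate $1/t$. One has $\omega_{g\cdot v}=g^{w_1+w_2}\omega_v$.

The curve $E_v$ is a separable elliptic curve if and only if $\omega_v\ne0$. Let $V_m^\circ$ be the open set where this holds, and $Z_m$ its complement. The $1$-jets of $v$ at $m$ distinct points are independent, so $Z_m$ has codimension at least $m$. Reducing $\omega_v$ modulo a prime of degree $m$ also shows that $|Z_m(\F_q)|/|V_m(\F_q)|\to0$ as $m\to\infty$.

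\subsection{The sheaves $\cE$ and $\cV$}
Let $\cE=R^1\pi_*\Lambda(1)$, where $\pi$ is the family of projective cubics over $\A^2$. It has weights $\le-1$ and the following properties.
\begin{enumerate}[({E}1)]
\item It is equivariant for the action of $\mathbb G_m$, and its stalk at the origin is $0$.
\item On the strict localisation at a non-zero point of $\delta=0$, there is an exact sequence $0\to\Lambda\to\cE\to\Lambda_{\delta\ne0}\to0$.
\item At a point of $\A^2(\F_Q)$, the trace of Frobenius is $\lambda(a,b)/Q$, where the cubic has $Q+1-\lambda(a,b)$ points. For a non-square $u$, the map $(a,b)\mapsto(u^{w_1/2}a,u^{w_2/2}b)$ changes the sign of Frobenius. The mean of $\lambda^2$ is $Q+O(1)$.
\end{enumerate}
For the last assertion, expanding the character sums gives $\sum_{a,b}\lambda^2=(Q-1)^3-(Q-1)$ in case (L), and $Q^2(Q-1)$ in case (W).

By a \emph{family} we mean a smooth variety $P$ with a pair $(a,b)\in\O(P)[t]^2$. For instance, $V_m$ is a family. For $v\in P$, let $\cE_v$ be the pull-back of $\cE$ to the $t$-line. For a finite set $S\subset k$, let $\cV_S$ be the first higher direct image with compact supports along $P\times(\A^1\smallsetminus S)\to P$, so that
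\[ (\cV_S)_v=\H^1_c(\A^1\smallsetminus S,\cE_v). \]
It has weights $\le0$, and we write $\cV=\cV_\varnothing$. For $y\in k$, let $\cE[y]$ be the pull-back of $\cE$ to $P$ by $(a(y),b(y))$. By (E1) and (E2), $\cE_v$ has no punctual sections. Hence $\H^0_c$ always vanishes, and for $y\notin S$ there is an exact sequence
\begin{equation}\label{punct}
0\to\cE[y]\to\cV_{S\cup\{y\}}\to\cV_S\to0.
\end{equation}

Call $v$ \emph{separable} if $w_1ab'\ne w_2a'b$ at $v$. This condition is open. It makes the elliptic curve non-isotrivial, so that $\H^2_c$ vanishes too. The Grothendieck--Ogg--Shafarevich formula then gives
\begin{equation}\label{GOS}
\dim\cV_v=-2+\sum_{x\in k}\big(2-\dim(\cE_v)_x\big)\le\deg\delta(a,b)-2.
\end{equation}
For $v\in V_m^\circ(\F_q)$ we have $\dim\cV_v\le12h$, and the trace formula reads
\begin{equation}\label{Euler}
\det(1-z\,\Fr\mid\cV_v)=\prod_{\wp}\det\big(1-z^{\deg\wp}\,\Fr_\wp\mid\cE_v\big)^{-1},
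\end{equation}
where $\wp$ runs over the primes of $\F_q[t]$. The value at $z=1$ is the number $\cL(v)$ of Theorem \ref{C}.

\section{Preliminaries on vanishing cycles}\label{s3}

\subsection{Local contributions to $\cV_S$}
Let $P$ be a family, and let $v\in P(k)$ be separable. Extend the pull-back of $\cE$ by zero from $P\times(\A^1\smallsetminus S)$ to $P\times\P^1$. Call $x\in\P^1(k)$ \emph{harmless} if, near $(v,x)$, this sheaf is either lisse, or lisse both on a divisor \'etale over $P$ and on its complement. By tameness, the projection to $P$ is universally locally acyclic for our sheaf near such a point.

Near $v$, the locus where local acyclicity fails is quasi-finite over $P$. In this situation, the vanishing cycles over the base $P$ are constructible and commute with every base change (\cite[Prop.\ 6.1]{Or}, \cite[Prop.\ 1.8]{Sai}). For $x\in\P^1(k)$, let $\Phi_x$ be their degree $1$ part at $(v,x)$. It is a sheaf on $P_{(v)}$, and it depends only on our sheaf on the strict localisation at $(v,x)$.

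\begin{lemm}\label{vc}
Over the separable locus of $P$, all cospecialisation maps of $\cV_S$ are injective. If a finite set $\Sigma$ contains every point which is not harmless, there is an exact sequence on $P_{(v)}$, whose first term is a constant sheaf:
\[ 0\to(\cV_S)_v\to\cV_S\to\bigoplus_{x\in\Sigma}\Phi_x\to0. \]
\end{lemm}

\begin{proof}
We may assume that all points of $P$ are separable. The affine cubics form a hypersurface in $P\times(\A^1\smallsetminus S)\times\A^2$, on which $\Lambda[\dim P+2]$ is perverse. The map $f$ from this hypersurface to $P$ is affine, so $Rf_!\Lambda[\dim P+2]$ lies in ${}^pD^{\ge0}$ by Artin vanishing \cite[\S4.1]{BBD}. The part on which $y\mapsto-y$ acts by $-1$ is $\cV_S(-1)[\dim P]$. Thus $\cV_S$ has no non-zero local section with nowhere dense support, which is the first assertion.

By proper base change, the vanishing cycles give an exact sequence
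$(\cV_S)_v\to\cV_S\to\bigoplus_x\Phi_x\to\H^2_c(\A^1\smallsetminus S,\cE_v)$. Its last term is $0$, and its first map is injective.
\end{proof}

\subsection{Versal deformations}\label{s32}
Let $v\in V_m^\circ(k)$ and $x\in\P^1(k)$. Put $\tau=t-x$, or $\tau=1/t$ if $x=\infty$. The germ at $x$ of $(a,b)=(\alpha A,\beta B)$ lies in $L_x=\alpha k[[\tau]]\oplus\beta k[[\tau]]$. Two elements of $L_x$ are \emph{equivalent} if $\gamma_1(\tau)=u\cdot\gamma_2(\rho\tau)$ for some units $u,\rho$. For $\gamma=(a,b)\in L_x$, consider the $k[[\tau]]$-module
\[ T(\gamma)=L_x\big/\big\langle(w_1a,w_2b),\ (\tau\partial_\tau a,\tau\partial_\tau b)\big\rangle. \]
An equivalence identifies these modules, semilinearly. Taking the determinant of the two relations shows that, for the germ of $v$, the module has dimension
\[ \mu_x(v)=1+\ord_x\omega_v. \]
In particular it is killed by $\tau^{\mu_x(v)}$.

Choose a pair of polynomials $\gamma_x$ equivalent to the germ of $v$, and pairs of polynomials $e_i\in L_x$ which form a basis of $T(\gamma_x)$. The affine space $M_x=\gamma_x+\sum_ike_i$ is a family in the variable $\tau$.

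\begin{lemm}\label{versal}
There are a morphism $s_x:(V_m)_{(v)}\to(M_x)_{(\gamma_x)}$ and units $u,\rho$ on $(V_m\times\P^1)_{(v,x)}$ such that
\begin{equation}\label{eqv}
(a,b)(\tau)=u\cdot s_x(\rho\tau).
\end{equation}
If $\Sigma$ is a finite set with $\sum_{x\in\Sigma}\mu_x(v)\le2m+1$, then $(s_x)_{x\in\Sigma}$ has surjective differential at $v$.
\end{lemm}

\begin{proof}
Equation \eqref{eqv} has a solution modulo the maximal ideal of $v$. The linear map
\[ (\dot u,\dot\rho,\dot s)\mapsto\dot u\,(w_1a,w_2b)+\dot\rho\,\tau\partial_\tau(a,b)+\textstyle\sum_i\dot s_ie_i, \qquad\text{where }(a,b)=\gamma_x, \]
is onto $L_x$. We can therefore solve modulo the successive powers of that ideal. This gives a formal solution in which the coordinates of $s_x$ do not involve $\tau$.

The equation is polynomial in the unknowns and in $v,\tau$. Popescu's nested approximation theorem \cite[Thm.\ 1]{Po} says that a formal solution of such a system can be approximated to any order by algebraic power series, with the same nested restrictions on the variables. This gives $s_x$, $u$ and $\rho$.

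Differentiating \eqref{eqv} shows that $ds_x$ sends $(\dot A,\dot B)$ to the class of $(\alpha\dot A,\beta\dot B)$ in $T(\gamma_x)$, through the chosen equivalence. Under the stated inequality, $V_m\to\bigoplus_xL_x/\tau^{\mu_x(v)}L_x$ is onto by interpolation. The last assertion follows.
\end{proof}

By (E1) and base change, $\Phi_x$ is the pull-back by $s_x$ of the sheaf of vanishing cycles of $M_x$ at $(\gamma_x,0)$. If $x\in S\cup\{\infty\}$, the latter is formed after extending by zero along $\tau=0$. Similarly, $\cE[x]$ and the locus where $\tau^{w_1}\mid A$ and $\tau^{w_2}\mid B$ are pulled back by $s_x$.

\subsection{A singularity with large monodromy}
Put $k_i=5w_i/2$. Call a germ \emph{special} if it has the form $(\tau^{k_1}a_1,\tau^{k_2}b_1)$, where
\[ a_1b_1\cdot\delta(a_1,b_1)\cdot(w_1a_1b_1'-w_2a_1'b_1)\quad\text{is a unit.} \]
We consider such germs only at points where $\alpha\beta\ne0$. With $(c_1,c_2)=(a_1(0),b_1(0))$, a special germ is equivalent to
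\[ \gamma=\big(\tau^{k_1}(c_1+\tau),\ c_2\tau^{k_2}\big). \]
Indeed, for both germs the function $a^{w_2}/b^{w_1}$ is \'etale at $0$, with the same non-zero value. A change of variable makes the two functions equal, and the germs then differ by a unit.

The relations defining $T(\gamma)$ are generated by $(\tau^{k_1+1},0)$ and $(w_1c_1\tau^{k_1},w_2c_2\tau^{k_2})$. We may thus take for $M_x$ the space $M$ of pairs of polynomials with the same leading terms as $\gamma$. Let $\Phi$ be its sheaf of vanishing cycles at $(\gamma,0)$, for $S=\varnothing$.

\begin{prop}\label{local}
For every $n\ge1$, one has $\Hom(\wedge^n\Phi,\Lambda)=0$ on $M_{(\gamma)}$.
\end{prop}

\begin{proof}
Let $W$ be the family of pairs with leading terms $(c_1\tau^{k_1},c_2\tau^{k_2})$. On $W$, the polynomial $\delta(a,b)$ has constant degree $d_0\in\{15,30\}$, and the monodromy at $\infty$ is $-1$. Let $w$ be a geometric generic point of $W$, and $\Gamma$ the absolute Galois group of $F=k(W)$. At $w$ the polynomial $\delta(a,b)$ is squarefree. Hence $\cV$ is generically pure, of rank $d_0-2$.

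\emph{Step 1: $\cV_w$ is an irreducible $\Gamma$-module.} Over $\F_Q$, the trace function of $\cV$ on $W$ is $-Q^{-1}\sum_{\tau\in\F_Q}\lambda(a(\tau),b(\tau))$, and it is bounded independently of $Q$. The values of $(a,b)$ at two distinct points are independent and uniformly distributed. By (E3), the mean square of the trace tends to $1$ as $Q\to\infty$. By Deligne's semisimplicity theorem and the orthogonality relations, $\cV_w$ is irreducible.

\emph{Step 2: $\wedge^n\cV_w$ has no $\Gamma$-coinvariants for $n\ge1$.} Choose $w_0\in W(k)$ such that $(a(0),b(0))\ne(0,0)$, and $\delta(a,b)$ has a double zero at $0$ and simple zeros elsewhere. Such a point exists: as $k_i\ge5$, fixing the $2$-jet at $0$ leaves the $1$-jet at any other point free, and a multiple zero there is a condition of codimension $2$.

Apply Lemma \ref{vc} at $w_0$, with $\Sigma=\{0\}$. Constant sheaves have no vanishing cycles. So (E2) identifies $\cV_w/\cV_{w_0}$ with the space of functions on the two zeros of $\delta(a,b)$ near $0$, modulo constants. These zeros are conjugate over $W_{(w_0)}$, because the divisor $\delta(a,b)=0$ in $W\times\A^1$ is smooth at $(w_0,0)$.

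Hence some $s\in\Gamma$ acts as a reflection: there is $x\ne0$ with $sx=-x$ and $(s-1)\cV_w=\Lambda x$. Then $s(x\wedge y)=-x\wedge y$ for all $y\in\wedge^{n-1}\cV_w$. By Step 1 the conjugates of $x$ span $\cV_w$, which proves the claim.

\emph{Step 3: comparison of $W$ with $M$.} On $M$ the degree of $\delta(a,b)$ is constant. Moreover $\delta(\gamma)=\tau^{d_0}\delta(c_1+\tau,c_2)$ has simple zeros away from $0$. So Lemma \ref{vc} gives $\Phi=\cV/\cV_\gamma$. The cospecialisation maps of $\Phi$ are injective, and by \eqref{GOS} its stalks have dimension at most $d_0-2$.

Consider the two families over $W\times\A^1$ given by
\[ \psi_1=\big(a+\epsilon^2\tau^{k_1+1},\ b\big)\qquad\text{and}\qquad\psi_2(\tau)=\epsilon^5\cdot\psi_1(\tau/\epsilon^2), \]
where $\epsilon$ is the coordinate on $\A^1$. For $\epsilon\ne0$ they have isomorphic sheaves $\cV$. At $\epsilon=0$, the first is $W$. The second takes its values in $M$, and equals $\gamma$ at $\epsilon=0$. It therefore defines a map $\mathrm{Spec}\,F[[\epsilon]]\to M_{(\gamma)}$.

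Let $\xi$ be the geometric generic point of this trait. By Lemma \ref{vc}, the Galois module $\cV_\xi$ contains both the trivial module $\cV_\gamma$ and the irreducible module $\cV_w$. So $\cV_w$ embeds in $\Phi_\xi$. Comparing dimensions, we find that $\cV_w\simeq\Phi_\xi$, and that $\Phi_\xi$ maps isomorphically to the generic stalk of $\Phi$. A non-zero map $\wedge^n\Phi\to\Lambda$ is non-zero at the generic point, hence at $\xi$. This contradicts Step 2.
\end{proof}

\section{The stability theorem}\label{s4}

\subsection{Statement}
For a smooth connected variety $V$, a closed subset $Y$ and a sheaf $\cT$ on $V$, put
\[ \Ext^d(V,Y;\cT)=\Ext^d_V(\cT,\Lambda_{V\smallsetminus Y}). \]
We use three properties of these groups.
\begin{enumerate}[({X}1)]
\item A map $f:V'\to V$ with $f(Y')\subset Y$ induces a pull-back $\Ext^d(V,Y;\cT)\to\Ext^d(V',Y';f^*\cT)$. It is zero if $f(V')\subset Y$.
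\item The group $\Ext^d(V,\varnothing;\cT)$ is dual to $\H_c^{2\dim V-d}(V,\cT)(\dim V)$. If $Y$ is smooth, a long exact sequence relates $\Ext^*(V,Y;\cT)$, $\Ext^*(V,\varnothing;\cT)$ and $\Ext^*(Y,\varnothing;\cT)$. If also $\cT$ has weights $\le-r$, then $\Ext^d(V,Y;\cT)$ has weights $\ge r+\max(d-1,0)$, by \cite{De}.
\item Let $\mathcal C$ be a smooth curve and $\cT$ a mixed sheaf on $\mathcal C\times V$. Suppose that $\Ext^i(V,Y;\cT_s)$ has weights $\ge w$ for all $s\in\mathcal C(k)$ and $i\le d$. Then so does $\Ext^d(\mathcal C\times V,\mathcal C\times Y;\cT)$.
\end{enumerate}
To check (X3), note that $\Ext^i(V,Y;\cT_s)$ is dual to $\H_c^{-i}(V,\cT_s\otimes\mathbb D\Lambda_{V\smallsetminus Y})$, where $\mathbb D$ is Verdier duality. The latter groups are the stalks of a sheaf $\mathcal M_i$ on $\mathcal C$, of weights $\le-w$ for $i\le d$. By the Leray spectral sequence, the dual of the group in (X3) is built from subquotients of $\H_c^{2-j}(\mathcal C,\mathcal M_{d-j})(1)$ with $j\ge0$. These have weights $\le-w$.

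Call a sheaf on $V_m$ \emph{admissible of level $r$} if it has the form
\[ \cT=\wedge^n\cV_S\otimes\cE[y_1]\otimes\dots\otimes\cE[y_r], \]
with $n\ge0$, $S\subset k$ finite and $y_i\in k$. It has weights $\le-r$, and it restricts to the sheaf with the same data on $V_{m-1}\subset V_m$. Let $S^+$ be the set consisting of $S$, the $y_i$ and the zeros of $D$.

\begin{theo}\label{stab}
Let $m\ge1$ and $d\ge0$, and let $\cT$ be admissible of level $r$. Then all weights of $\Ext^d(V_m,V_{m-1};\cT)$ are at least $r+m-40(d+1)$.
\end{theo}

For $x\in k$, let $Y_x=(t-x)\cdot V_{m-1}\subset V_m$, and let $Y_\infty=V_{m-1}$. For a finite set $I\subset\P^1(k)$, put $Y_I=\bigcap_{x\in I}Y_x$.

\subsection{A vanishing result}

\begin{prop}\label{cube}
Let $c\ge1$ and $m\ge40c$. Let $\cT$ be admissible, and let $J\subset k\smallsetminus S^+$ have $2c$ elements. Put $U=V_m\smallsetminus\bigcup_{x\in J\cup\{\infty\}}Y_x$. Then $\Ext^d_{V_m}(\cT,\Lambda_U)=0$ for $d<c$.
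\end{prop}

\begin{proof}
The complex $\cK=R\mathcal{H}om(\cT,\Lambda_U)$ is equivariant for the action of $\mathbb G_m$, which contracts $V_m$ to the origin. Hence $R\Gamma(V_m,\cK)$ is the stalk $\cK_0$ (see \cite[Lem.\ 6]{Br}). We must show that this stalk lies in degrees $\ge c$.

\emph{Step 1: a cone through the origin.} For $v=(A,B)$, put $\delta_v=AB(DA-B)$ in case (L), and $\delta_v=4A^3+27B^2$ in case (W). A general point $v_1=(A_1,B_1)$ of $V_{m-6c-1}$ has the following properties:
\begin{enumerate}[(a)]
\item the zeros of $\delta_{v_1}$ in $k$ are simple and lie outside $S^+$;
\item $\ord_x\omega_{v_1}\le1$ for all $x\in\P^1(k)$;
\item $A_1B_1\delta_{v_1}\omega_{v_1}$ does not vanish on $J$.
\end{enumerate}
Indeed, the $2$-jet of $v_1$ at any point is arbitrary, so the conditions at any finite set of points hold generically. At $x\in k\smallsetminus S^+$, the condition $v_1(x)=0$ has codimension $2$. If $v_1(x)\ne0$, a multiple zero of $\delta_{v_1}$ at $x$ has codimension $2$, since the curve $\delta=0$ is smooth there. So does a multiple zero of $\omega_{v_1}$: its value is a non-constant affine function of $v_1'(x)$, and its derivative is one of $v_1''(x)$.

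Let $\Pi=\prod_{x\in J}(t-x)$, and let $G\simeq\A^{c+1}$ be the space of polynomials of degree at most $c$. Define
\[ \phi:G\to V_m,\qquad g\mapsto g\cdot\big(\Pi^{k_1}A_1,\Pi^{k_2}B_1\big). \]
Then $\phi(0)=0$, and $\phi(G)\subset Y_I$ for all $I\subset J\cup\{\infty\}$.

\emph{Step 2: the stalks along the cone.} Let $v=\phi(g)$ with $g\in G(k)$ non-zero. We claim that $\cK_v$ lies in degrees $\ge c$.

Let $\Sigma$ consist of $J$, $\infty$ and the zeros of $g$. By (a), all other points are harmless, and $\cE[y]$ is lisse near $v$ for $y\in S^+\smallsetminus\Sigma$. The section $\omega_v$ is the product of $\omega_{v_1}$ and a section of degree $(w_1+w_2)(6c+1)$. So (b) gives
\[ \sum_{x\in\Sigma}\mu_x(v)\le2|\Sigma|+10(6c+1)\le66c+12\le2m+1. \]
By Lemma \ref{versal}, the map $(s_x)_{x\in\Sigma}$ is smooth at $v$.

On $(V_m)_{(v)}$ we have $\Lambda_U=\bigotimes_xs_x^*\Lambda_{U_x}$. Here $U_x$ is open in $(M_x)_{(\gamma_x)}$, and it omits the closed point when $x\in J$. By Lemma \ref{vc}, $\cT$ has a filtration whose graded pieces are sums of sheaves $\bigotimes_xs_x^*\cT_x$. Each $\cT_x$ is an exterior power of the vanishing cycles of $M_x$, tensored with some copies of $\cE[0]$ if $x$ is one of the $y_i$.

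Now $R\mathcal{H}om$ commutes with smooth pull-back and with external tensor products. (On strict localisations one checks this modulo powers of $\ell$, where the sheaves spread out.) Therefore $\cK_v$ is a successive extension of complexes
\[ \bigotimes_{x\in\Sigma}R\Hom(\cT_x,\Lambda_{U_x}). \]
Every factor lies in degrees $\ge0$. At least $c$ points $x\in J$ satisfy $g(x)\ne0$. At such a point the germ of $v$ is special by (c), so we may take $M_x=M$, and then $\cT_x=\wedge^i\Phi$ for some $i$. We have $\Hom(\wedge^i\Phi,\Lambda_{U_x})=0$: for $i\ge1$ by Proposition \ref{local}, and for $i=0$ because $U_x$ omits the closed point. So at least $c$ factors lie in degrees $\ge1$, as claimed.

\emph{Step 3: the stalk at the origin.} The sheaf $\Lambda_U$ has a resolution whose $j$-th term is $\bigoplus_{|I|=j}\Lambda_{Y_I}$, with $I\subset J\cup\{\infty\}$. So $\cK$ is a successive extension of the complexes $\cK_I[-|I|]$, where $\cK_I=R\mathcal{H}om_{Y_I}(\cT,\Lambda)$.

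Since $Y_I$ is smooth and $\cT[\dim Y_I]\in{}^pD^{\le0}(Y_I)$, duality gives $\cK_I[\dim Y_I]\in{}^pD^{\ge0}(Y_I)$. Factor $\phi:G\to Y_I$ as its graph, which is a regular embedding, followed by a smooth projection. Restriction to a Cartier divisor lowers perverse degrees by at most one \cite[4.1.10]{BBD}. It follows that $\phi^*\cK_I[\dim G]\in{}^pD^{\ge0}(G)$, and the same then holds for $\phi^*\cK[\dim G]$.

Thus the cohomology of $\phi^*\cK$ with supports at $0$ vanishes in degrees $\le c$. For $d<c$, the group $\H^d(\cK_0)$ therefore embeds in $\H^d(G_{(0)}\smallsetminus\{0\},\phi^*\cK)$, which vanishes by Step 2.
\end{proof}

\subsection{Proof of Theorem \ref{stab}}
We argue by induction on $m$, for all $d$ and all admissible sheaves at once. Put $w=r+m-40(d+1)$. If $m\le40(d+1)$, the result follows from (X2). Assume that $m>40(d+1)$, and let $\xi$ lie in the part of $\Ext^d(V_m,V_{m-1};\cT)$ of weights $<w$. We show that $\xi=0$.

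\emph{Step 1: $\xi$ restricts to zero on $(Y_x,Y_x\cap Y_\infty)$, for every non-zero $x\in k\smallsetminus S^+$.} Let $\mathcal C\subset\A^1$ be the set of $s$ such that $sy\ne1$ for all $y\in S^+$. Consider
\[ f:\mathcal C\times V_{m-1}\to V_m,\qquad(s,v)\mapsto(1-st)\cdot v, \]
and let $\mathrm{pr}$ be the projection to $V_{m-1}$. By (E1), multiplication by $1-st$ replaces $\cE_v$ by its extension by zero from $\{st\ne1\}$. We thus have an exact sequence
\[ 0\to\cT'\to f^*\cT\to\mathrm{pr}^*\cT\to0, \]
in which $\cT'$ vanishes over $s=0$.

Over $s\ne0$, the sequence \eqref{punct} with $y=1/s$ shows that $\cT'_s$ is an extension of direct summands of admissible sheaves of levels $r+1$ and $r+2$. By induction, $\Ext^i(V_{m-1},V_{m-2};\cT'_s)$ has weights at least $(r+1)+(m-1)-40(d+1)=w$ for all $i\le d$. By (X3), the image of $f^*\xi$ in the $\Ext^d$ of $\cT'$ vanishes. So $f^*\xi$ comes from a class
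\[ \zeta\in\Ext^d(\mathcal C\times V_{m-1},\mathcal C\times V_{m-2};\mathrm{pr}^*\cT). \]
As $\mathcal C$ is connected, the restriction $\zeta_s$ of $\zeta$ to a fibre does not depend on $s$. But $\zeta_0=f_0^*\xi=0$ by (X1), because $f_0$ has image $V_{m-1}$. Hence $f_s^*\xi=0$ for all $s$. For $s=1/x$, this is the claim.

\emph{Step 2: conclusion.} Take $c=d+1$, and choose $J$ as in Proposition \ref{cube}, with $0\notin J$. The resolution of $\Lambda_U$ by the sheaves $\Lambda_{Y_I\smallsetminus Y_\infty}$, for $I\subset J$, gives a spectral sequence
\[ E_1^{j,i}=\bigoplus_{I\subset J,\ |I|=j}\Ext^i(Y_I,Y_I\cap Y_\infty;\cT)\ \Longrightarrow\ \Ext^{i+j}_{V_m}(\cT,\Lambda_U). \]
We have $\xi\in E_1^{0,d}$, and $d_1\xi=0$ by Step 1.

Multiplication by $\prod_{x\in I}(t-x)$ identifies $(V_{m-j},V_{m-j-1})$ with $(Y_I,Y_I\cap Y_\infty)$. It pulls $\cT$ back to the admissible sheaf of level $r$ in which $S\cup I$ replaces $S$. By induction, for $j\ge2$ the weights of $E_1^{j,d+1-j}$ are at least
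\[ r+m-j-40(d+2-j)=w+39j-40\ge w. \]
So all differentials vanish on $\xi$. Since $E_\infty^{0,d}=0$ by Proposition \ref{cube}, we obtain $\xi=0$. \hfill$\Box$

\section{The mean central value}\label{s5}

For $n\ge0$ and a power $Q$ of $q$, put
\[ u_m(n,Q)=\frac{(-1)^n}{|V_m(\F_Q)|}\sum_{v\in V_m^\circ(\F_Q)}\Tr(\Fr\mid\wedge^n\cV_v). \]

\subsection{The number of Frobenius eigenvalues}
Say that a function of $Q=q^i$ has \emph{size} at most $R$ if it is a sum of at most $R$ terms $\pm\theta^i$, with $\theta\in\mathbb C^\times$. We use Katz's bound \cite{Ka} (see also \cite[\S1]{WZ}): the compactly supported Betti numbers of a subvariety of $\A^N$ defined by $N'$ equations of degree at most $d$ have sum at most $3(d+2)^{N+N'}$.

\begin{lemm}\label{size}
There is an absolute constant $C_1$ such that $u_m(n,\cdot)$ has size at most $C_1^{\,h+n+1}$.
\end{lemm}

\begin{proof}
By \eqref{Euler}, for $v\in V_m^\circ(\F_Q)$ we have
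\[ (-1)^n\Tr(\Fr\mid\wedge^n\cV_v)=\sum_{f}\ \prod_{\wp^j\|f}\Tr(\Fr_\wp\mid\Sym^j\cE_v), \]
where $f\in\F_Q[t]$ is monic of degree $n$. It suffices to bound the size of the sum of the right-hand side over $V_m$, and over $Z_m$.

Write uniquely $f=f_1f_2\cdots$, with $f_j$ monic, $f_1$ squarefree and $f_{j+1}\mid f_j$. There are at most $2^n$ choices for the degrees of the $f_j$, and we fix one. On the variety of all $(v,f_1,f_2,\dots)$, the product above is the trace function of the sheaf with stalks $\bigotimes_x\Sym^{\ord_xf}(\cE_v)_x$. This is a direct summand of the sheaf $\mathcal G$ with stalks $\bigotimes_j\bigotimes_{f_j(x)=0}(\cE_v)_x$.

Now add to the data, for each $j$, a point $(x_j,y_j)$ of the affine cubic $E_v$ over the ring $k[t]/(f_j)$, and a unit $z_j$ of that ring. Call the resulting variety $\mathcal X$. In the compactly supported cohomology of the product of an affine cubic with $\mathbb G_m$, the part on which both $y\mapsto-y$ and $z\mapsto1/z$ act by $-1$ is the stalk of $\cE(-1)$, in degree $2$. By the K\"unneth formula, $\mathcal G(-n)[-2n]$ is a direct summand of the direct image with compact supports of $\Lambda_{\mathcal X}$. The size in question is thus at most the sum of the compactly supported Betti numbers of $\mathcal X$.

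We describe $\mathcal X$ by introducing, as further unknowns, the coefficients of:
\begin{itemize}
\item the quotients $f_j/f_{j+1}$, and the inverses of $f_1'$ modulo $f_1$ and of $z_j$ modulo $f_j$;
\item the remainders of $(\alpha A,\beta B)$ modulo $f_1$, then of these remainders modulo $f_2$, and so on;
\item the quotient in each of these congruences, and in the equation of the cubic modulo each $f_j$.
\end{itemize}
These unknowns are uniquely determined. As $\sum_j\deg f_j=n$, we obtain $O(h+n+1)$ equations of degree at most $3$ in $O(h+n+1)$ variables. For $Z_m$ we add the quadratic equations $D\omega_v=0$. Katz's bound concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
Since $m\le h$, the hypothesis forces $\log q\ge C_0$. We may thus assume that $q$ exceeds any absolute constant.

By Theorem \ref{stab} and (X2), the weights of $\Ext^d(V_m,V_{m-1};\wedge^n\cV)$ are at least
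\[ \max\{d-1,\ m-40(d+1)\}\ge(m-80)/41. \]
By (X2) and the trace formula, $u_m(n,q^i)-u_{m-1}(n,q^i)$ is a sum of terms $\pm\theta^i$. Each $\theta$ is either the inverse of a Frobenius eigenvalue on one of these groups, or comes from $Z_m$ or $Z_{m-1}$, which have codimension at least $m-1$. In all cases $|\theta|\le q^{1-m/82}$.

The functions $i\mapsto\theta^i$ are linearly independent. By Lemma \ref{size}, at most $2C_1^{h+n+1}$ terms survive cancellation. Therefore
\[ |u_m(n,q)-u_{m-1}(n,q)|\le2\,C_1^{\,m+e+n+1}\,q^{1-m/82}\qquad\text{for all }m\ge1. \]
Keep $D$ and $n$ fixed, and assume that $q^{1/82}\ge2C_1$. Summing a geometric series, we see that $u_m(n,q)$ has a limit $u(n)$ as $m\to\infty$, and that
\begin{equation}\label{conv}
|u_m(n,q)-u(n)|\le2\,C_1^{\,h+n+1}\,q^{1-m/82}.
\end{equation}

To compute $u(n)$, recall that $Z_m(\F_q)$ becomes negligible as $m\to\infty$, and that $v$ becomes uniformly distributed modulo any fixed polynomial. So \eqref{Euler} gives
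\[ \sum_{n\ge0}u(n)z^n=\prod_\wp\ \sum_{j\ge0}z^{j\deg\wp}\,\mathbb E_{v\bmod\wp}\Tr(\Fr_\wp\mid\Sym^j\cE_v). \]
Write $Q=q^{\deg\wp}$. The terms with $j$ odd vanish by (E3). The mean for $j=2$ is $O(Q^{-2})$: by (E3) if $\wp\nmid D$, and because the cubic is singular if $\wp\mid D$. For $j\ge4$ it is at most $(j+1)Q^{-j/2}$ in absolute value.

For $|z|\le2$, the factor at $\wp$ is thus $1+O(16^{\deg\wp}Q^{-2})$, and the product is $1+O(1/q)$. Let $\mathfrak S_D$ be its value at $z=1$. By Cauchy's inequality, $u(n)=O(2^{-n})$.

The mean of $\cL$ is $\sum_{n\le12h}u_m(n,q)$. By \eqref{conv}, it equals $\mathfrak S_D+O(2^{-h}+C_2^{\,h}q^{1-m/82})$ for an absolute constant $C_2$. It remains to take $C_0\ge82\log(2C_2)$. \hfill$\Box$

\medskip
From now on we take $C_0$ so large that $\mathfrak S_D\ge3/4$.

\section{Curves of large height and small conductor}\label{s6}

The next estimate is an infinitesimal version of the classical Wronskian proof of Szpiro's inequality.

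\begin{prop}\label{count}
There is an absolute constant $C_3$ such that, for all integers $h,\nu\ge1$, at most $C_3^{\,h}q^{\nu-2h+2}$ separable curves $E/K$ have $H(E)=q^h$ and $N(E)\le q^\nu$. There is none unless $2h\le\nu$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a dimension bound.} Take a minimal model $(A,B)$ of such a curve, and put $\Delta=4A^3+27B^2$. Write $\Delta=c\Delta_0$ with $\Delta_0$ monic, and $\Delta_i=g_i\Delta_{i+1}^2$ with $g_i$ monic and squarefree, until $\Delta_i=1$. Let $f_i$ be the radical of $\Delta_i$. Then
\[ g_i\mid f_i,\qquad f_{i+1}\mid f_i,\qquad f_0\mid\Delta_0. \]
Since $\deg\Delta_i\le12h/2^i$, there are $\exp(O(h))$ choices for the degrees, and we fix one. With the quotients as further unknowns, the above relations define an affine variety by equations of degree at most $3$ in $O(h)$ variables. By B\'ezout's inequality, the degrees of its irreducible components have sum $\exp(O(h))$. A component of degree $d$ and dimension $s$ contains at most $dq^s$ points with coordinates in $\F_q$. It is therefore enough to show that every component through our point has dimension at most $\nu-2h+2$.

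Let $(A,B)$ now be the generic point of such a component. It is minimal, and $\omega=2AB'-3A'B\ne0$, since these conditions are open. The zeros of $\Delta$ are those of $f_0$, and they remain distinct at our point. The degree of $\Delta$ is also unchanged there. So the generic conductor has degree at most $\nu$.

Let $F$ be generated over $k$ by the coefficients of $A,B$ and the zeros of $\Delta$. It is a finite extension of the function field of the component. The dimension we seek is thus at most $\dim_F\mathrm{Der}_k(F)$.

\emph{Step 2: orders of vanishing.} For a derivation $\partial$ of $F[t]$, put $\eta_\partial=2A\partial B-3B\partial A$. Then
\[ 27B\,\eta_\partial=A\,\partial\Delta-3\Delta\,\partial A. \]
Let $x\in\P^1$ be a zero of $\Delta$, of order $i_x$ and conductor exponent $n_x$. Write $a=\ord_xA$ and $b=\ord_xB$. If $\partial$ does not lower orders at $x$, then
\begin{equation}\label{ord}
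\ord_x\eta_\partial\ge\max\{a+b,\ i_x+a-b\}\ge i_x-n_x+1.
\end{equation}
The second inequality is clear if $(a,b)=(0,0)$ or $(2,3)$. In the other cases $n_x=2$ and $i_x=\min(3a,2b)\le10$, by minimality. Then $a+b\ge5i_x/6>i_x-2$.

Let $\partial\in\mathrm{Der}_k(F)$ act on coefficients. For a finite zero $x$, apply \eqref{ord} to the derivations $(t-x)\frac d{dt}$ and $\partial+(\partial x)\frac d{dt}$. We find that $\omega$ and $\eta_\partial$ are divisible by $\prod_{x\neq\infty}(t-x)^{i_x-n_x}$, and that the quotients $R$ and $R_\partial$ satisfy
\begin{equation}\label{rel}
R_\partial(x)+(\partial x)R(x)=0\qquad\text{at every finite zero $x$ of $\Delta$.}
\end{equation}
Likewise $\omega$ and $\eta_\partial$, as sections of $\O(10h-2)$ and $\O(10h)$, vanish to order at least $i_\infty-n_\infty$ at $\infty$. As $\sum_x(i_x-n_x)\ge12h-\nu$, both $R$ and $R_\partial$ have degree at most $\nu-2h$. Since $R\ne0$, we get $2h\le\nu$.

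\emph{Step 3: counting derivations.} Let $s\le\nu-2h$ be the number of finite zeros of $\Delta$ at which $R$ vanishes. By \eqref{rel}, $R_\partial$ vanishes at these $s$ points, and it determines $\partial x$ at the other zeros. So the image of $\partial\mapsto(R_\partial,(\partial x)_x)$ has dimension at most $(\nu-2h+1-s)+s$.

If $\partial$ lies in the kernel, then $\partial A/2A=\partial B/3B$. This function can have a pole only at a common zero $x$ of $A$ and $B$, and it has none there because $\partial x=0$. It is therefore constant, and the constant determines $\partial$. Hence $\dim_F\mathrm{Der}_k(F)\le\nu-2h+2$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s7}

Throughout this section $q$ is fixed, and $\nu=\log X/\log q$.

\subsection{The size of $\sha(E_v)$}
Take $D=t^{2e}$ in case (L), and $D$ monic squarefree of degree $2e$ in case (W). For $v\in V_m^\circ(\F_q)$, write $(\alpha A,\beta B)=g\cdot(a_0,b_0)$, where $(a_0,b_0)$ is minimal at all places and $g$ is a section of $\O(\iota(v))$. Then $H(E_v)=q^{h-\iota(v)}$. Listing the places of bad reduction gives
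\begin{equation}\label{cond}
\deg\cN(E_v)\le\begin{cases}4m+2h+4&\text{in case (L)},\\ 8m+4h&\text{in case (W)}.\end{cases}
\end{equation}

\begin{prop}\label{many}
Let $\epsilon>0$. Assume that $m\ge C_0h/\log q$, and that $h$ is large in terms of $q$ and $\epsilon$. Then at least $q^{-\epsilon h}|V_m(\F_q)|$ points $v\in V_m^\circ(\F_q)$ satisfy
\[ \iota(v)\le\epsilon h,\qquad L(E_v,q^{-1})\ne0,\qquad|\sha(E_v)|\ge q^{(1-3\epsilon)h}. \]
\end{prop}

\begin{proof}
We first check that $|\cL(v)|\le q^{o(h)}$, uniformly in $v$ and $D$. The eigenvalues $z_j$ of Frobenius on $\cV_v$ satisfy $|z_j|\le1$, and the trace formula gives $|\sum_jz_j^i|\le\min(2q^{i/2},12h)$. For fixed $\rho\in(0,1)$ and $|z|\le1$, one has $|1-z|\le\frac2{1+\rho}|1-\rho z|$. Hence
\[ \log|\cL(v)|\le12h\log\frac2{1+\rho}+\sum_{i\ge1}\frac{\rho^i}i\min(2q^{i/2},12h). \]
The last sum is $o(h)$, and we let $\rho$ tend to $1$.

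By Theorem \ref{C}, the mean of $\cL$ is at least $1/2$ for large $h$. So a proportion at least $q^{-o(h)}$ of the points $v$ satisfy $\cL(v)\ge1/4$.

Next we bound $\iota(v)$. In case (W), $g^2$ divides $A$. In case (L), the finite part of $g^2$ divides $B$, and its part at $\infty$ divides $A$. Since $A,B\ne0$, a given $g$ of degree $i$ imposes $2i$ independent linear conditions on $v$. There are at most $2q^i$ such $g$ up to scalars. The points with $\iota(v)>\epsilon h$ thus form a proportion $O(q^{-\epsilon h})$, and we discard them.

For a remaining point, $\cL(v)/L(E_v,q^{-1})$ is a product of at most $\iota(v)+1$ inverse Euler factors, each in $(0,q]$. So $L(E_v,q^{-1})\ge q^{-\epsilon h-1}/4$. Now \eqref{BSD} gives $|\sha(E_v)|\ge q^{(1-2\epsilon)h-o(h)}$.
\end{proof}

\subsection{The lower bound}
Let $C\ge2C_0$ and $1/12\le\sigma<1/2-C/\log q$. Let $\epsilon>0$ be so small that $\sigma'=\sigma/(1-3\epsilon)$ still satisfies $\sigma'<1/2-C/\log q$. Put $h=\lceil\sigma'\nu\rceil$.

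If $\sigma'\ge1/6$, we use case (L), with $m=\lfloor(\nu-2h-4)/4\rfloor\le h$. As $X\to\infty$,
\[ \frac mh\to\frac{1-2\sigma'}{4\sigma'}\ge\frac12-\sigma'>\frac{C_0}{\log q}. \]
The number of points $v$ is $q^{4m+2}\gg_qX^{1-2\sigma'}$.

If $\sigma'<1/6$, we use case (W), with $m=\lfloor(\nu-4h)/8\rfloor\le h$, and we let $D$ vary. Here $m/h$ tends to a limit greater than $1/4>C_0/\log q$. The number of pairs $(D,v)$ is $\gg q^{2e+10m}=q^{2h+8m}\gg_qX^{1-2\sigma'}$.

In both cases $N(E_v)\le X$, by \eqref{cond}. By Proposition \ref{many}, for a proportion at least $q^{-\epsilon h}$ of the pairs $(D,v)$, the curve $E_v$ is separable of analytic rank $0$, with $|\sha(E_v)|\ge X^\sigma$ and $\iota(v)\le\epsilon h$.

It remains to bound the number of these pairs which give the same curve. The curve determines $(a_0,b_0)$ up to $O(q)$ choices. There are $O_q(q^{\epsilon h})$ choices for $g$. There are then $q^{o(h)}$ choices for $D$, by the divisor bound. Hence
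\[ \cS_q(X,\sigma)\gg_{q,\epsilon}X^{1-2\sigma'}q^{-3\epsilon h}. \]
Letting $\epsilon$ tend to $0$ proves Theorem \ref{B}{\it(1)}.

\subsection{The upper bound}
Apply Theorem \ref{GS} with $\epsilon=1/\log q$. It shows that a curve counted by $\cS_q(X,\sigma)$ has $H(E)=q^h$ with $h\ge(\sigma-\epsilon)\nu-O_q(1)$. By Proposition \ref{count} we have $h\le\nu/2$, and summing over $h$ gives
\[ \cS_q(X,\sigma)\ll_qC_3^{\,\nu/2}X^{1-2\sigma+2\epsilon}=X^{1-2\sigma+(2+\frac12\log C_3)/\log q}. \]
This proves Theorem \ref{B}{\it(2)}, with $C=\max\{2C_0,\,2+\frac12\log C_3\}$. \hfill$\Box$

\end{document}
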